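# Computing the trace of functions of sparse symmetric matrices with a random diagonal in nearly linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the computation of $\operatorname{tr}f(A)$ when $f$ is singular at a point inside the spectrum of the sparse symmetric matrix $A$. The entries of $f(A)$ then need not decay exponentially, and the usual guarantees for probing are lost. We show that randomness on the diagonal removes this obstacle. Let $A$ be an arbitrary sparse symmetric matrix with bounded entries plus independent Gaussian or Cauchy diagonal entries of any fixed size. On two- and three-dimensional lattices, the trace and the diagonal of $f(A)$ can be computed to accuracy $\varepsilon$ in $n\log^{O(1)}(n/\varepsilon)$ operations. On planar and minor-free graphs of bounded degree, the cost is $n^{1+\alpha}\log^{O(1)}(n/\varepsilon)$ for every $\alpha>0$. This covers log-determinants, exact eigenvalue counts and the zero-temperature density of the Gaussian Anderson model, with no assumption of a gap, definiteness or localization. Both results follow from a theorem valid on every graph of bounded degree. Up to small factors, the numerical rank of the resolvent between two vertex sets is at most the effective conductance between them.

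## 1. Introduction

Many quantities attached to a large sparse symmetric matrix $A\in\mathbb R^{n\times n}$ have the form

$$\operatorname{tr}f(A)=\sum_{x=1}^n[f(A)]_{xx}.$$

Examples are the log-determinant, the trace of the inverse, the number of eigenvalues below a threshold, and the energy of a system of electrons.

Probing methods approximate this sum by a few quadratic forms built from a coloring of the graph of $A$ [FSS21]. Frommer, Rinelli and Schweitzer [FRS23] showed that, under decay or sign conditions, random signs in the probing vectors reduce the growth of the error from order $n$ to order $\sqrt n$. These bounds are strong when $f$ is well approximated by polynomials on the spectrum. They deteriorate as a singularity of $f$ approaches the spectrum. The same limitation affects linear-scaling methods in electronic structure theory, whose guarantees require a gap or a positive temperature [BBR13, Ett20].

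For indefinite matrices without a gap, the standard rigorous method combines a pole expansion with nested dissection [LRT79, LCYH13]. It needs about $n^{3/2}$ operations on planar graphs and $n^2$ on three-dimensional lattices. With matrix multiplication exponent $\omega$, these become $n^{\omega/2}$ and $n^{2\omega/3}$.

In this paper we consider

$$A=A_0+\operatorname{diag}(v_1,\dots,v_n),\tag{1.1}$$

where $A_0$ is an arbitrary sparse symmetric matrix and the $v_x$ are independent Gaussian or Cauchy variables. This is the setting of smoothed analysis. It also contains the Anderson model of a disordered solid, at every disorder strength. Our main result, Theorem 4.1, computes $\operatorname{tr}f(A)$ to high accuracy in nearly linear time on lattices of dimension at most three. It does so in almost linear time on all minor-free graphs of bounded degree.

The reason is that a random diagonal closes most of the channels through which a solution can cross a region. A cube of side $L$ in dimension $D$ has a cross section of order $L^{D-1}$, but an effective conductance of order $L^{D-2}$. We prove that the conductance bounds the numerical rank of the resolvent (Theorem 3.1). In three dimensions, the dense matrices in the elimination then have order about $L$ instead of $L^2$, and can be factored in less time than the volume $L^3$.

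### 1.1. Outline

Section 2 collects the tools we use. Section 3 proves the rank bound, and Section 4 derives the algorithms. Section 5 discusses related approaches, and Section 6 the limits of the result.

### 1.2. Notation

Let $\mathcal G$ be a graph on $V=\{1,\dots,n\}$ with maximum degree at most $\Delta$. The matrix $A_0$ is real and symmetric, its entries have modulus at most $\beta$, and its off-diagonal entries vanish outside the edges of $\mathcal G$. The $v_x$ are independent, with a common density $p$ that is centered Gaussian or Cauchy with scale $\sigma>0$.

The letters $C,c$ denote positive constants that may change from line to line. They may depend on $\Delta,\beta,p$ and the other parameters declared fixed.

We write $M_{X,Y}$ for a submatrix and $M_X=M_{X,X}$. The spectral and Frobenius norms are $\|\cdot\|$ and $\|\cdot\|_F$. The numerical rank is

$$\operatorname{rank}_\delta M=\min\{\operatorname{rank}M':\|M-M'\|\le\delta\}.$$

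A real function $\chi$ on a vertex set is identified with a diagonal matrix. Its energy is $\mathcal D(\chi)=\sum(\chi_x-\chi_y)^2$, summed over the edges inside that set. The effective conductance between $X$ and $Y$ is the least energy of a function equal to $0$ on $X$ and $1$ on $Y$. We put $\operatorname{clip}(t)=\min(1,\max(0,t))$.

Costs count exact arithmetic operations, comparisons, square roots, random samples and evaluations of scalar functions.

## 2. Review of basic methods

### 2.1. Pole expansions

**Definition 2.1.** A function $f$ is *sectorial* if it is analytic near the double sector $\{z\ne0:|\operatorname{Im}z|\le|\operatorname{Re}z|\}$ and satisfies $|f(z)|\le a(|z|+|z|^{-1})^a$ there, for a fixed integer $a\ge1$.

The sector has two components, so $f$ may have a jump or a pole at $0$. Examples are the extensions of $\log|t|$, $1/t$, $\operatorname{sign}t$, $|t|^s$ and $t\log|t|$. The Fermi–Dirac functions $1/(1+e^{t/T})$ are sectorial uniformly in $T>0$. A singularity at another fixed point is handled by shifting $A_0$.

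**Lemma 2.2.** Let $f$ be sectorial, $K\ge2$ and $0<\varepsilon<1/2$. One can compute $O(\log^2(K/\varepsilon))$ nodes $z_k$ on the rays $\pm e^{\pm \mathrm i\pi/8}\mathbb R_+$ and weights $c_k$ such that

$$\Big|f(t)-\sum_k\frac{c_k}{t-z_k}\Big|\le\varepsilon\qquad\text{for real }t\text{ with }K^{-1}\le|t|\le K.$$

Moreover, $|c_k|$, $|z_k|$ and $|z_k|^{-1}$ are at most $(K/\varepsilon)^C$.

*Proof.* Put $f_\rho(z)=f(z)(1+\rho^2(z^2+z^{-2}))^{-a-1}$ with $\rho=(\varepsilon/K)^C$. Then $|f(t)-f_\rho(t)|\le\varepsilon/2$ for the given $t$. In the sector we have $\operatorname{Re}z^{\pm2}\ge0$, and hence $|f_\rho(z)|\le C\rho^{-2a-2}\min(|z|,|z|^{-1})$.

Write Cauchy's formula for $f_\rho(t)$ along the four rays and substitute $z=\pm e^{s\pm\mathrm i\pi/8}$. The integrands are analytic for $|\operatorname{Im}s|\le\pi/16$. They are bounded there by $C\rho^{-2a-2}e^{-|\operatorname{Re}s|}$, uniformly in $t$. The trapezoidal rule with step $h$, truncated at $|s|\le S$, therefore has error at most $C\rho^{-2a-2}(e^{-c/h}+e^{-S})$ [TW14, Theorem 5.1]. Take $S$ and $1/h$ of order $\log(K/\varepsilon)$. ∎

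### 2.2. Elimination and compression

Let $M$ be complex symmetric with $\operatorname{Im}M\preceq-\tau I$, where $\tau>0$. This inequality passes to principal submatrices, Schur complements and real orthogonal congruences. All of these have inverses of norm at most $1/\tau$. Their norms, and their Lipschitz constants as functions of $M$, are polynomial in $1+\|M\|$ and $1+1/\tau$. For such a matrix $S$, split into two blocks,

$$[S^{-1}]_{21}=-S_{22}^{-1}S_{21}[S^{-1}]_{11}.\tag{2.1}$$

**Lemma 2.3** (from [HMT11, Theorem 10.5]). Let $X$ be a complex matrix with at most $n$ rows and $\operatorname{rank}_\delta X\le r$, where $r\ge1$. Multiply $[\operatorname{Re}X,\operatorname{Im}X]$ by a standard Gaussian matrix with $4r+1$ columns. Let $W$ be a real orthonormal basis of a space containing the range of the product. Then $\mathbb E\|X-WW^TX\|_F\le\sqrt{2n}\,\delta$.

Throughout, $2<\omega<3$ is an exponent for which $r\times r$ matrices can be multiplied in $O(r^\omega)$ operations. Strassen's $\omega=\log_27$ suffices. Inversion and QR factorization have the same cost [DDH07].

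### 2.3. Averaging over the diagonal

We use two standard facts; see [AW15].

First, a diagonal entry of $G=(A-\mathrm i\eta)^{-1}$, $\eta>0$, has the form $1/(v_x-w)$, where $\operatorname{Im}w>0$ and $w$ does not depend on $v_x$. Hence $\mathbb E\operatorname{Im}G_{xx}\le\pi\sup p$. This gives Wegner's estimate: for a principal submatrix of order $N$,

$$\mathbb P(\text{some eigenvalue lies in }[-\eta,\eta])\le2\pi N\eta\sup p.\tag{2.2}$$

Second, the Stieltjes transform $F$ of a positive measure of mass $m$ satisfies the weak-type inequality

$$|\{t\in\mathbb R:|F(t+\mathrm i0)|>\lambda\}|\le Cm/\lambda.\tag{2.3}$$

## 3. The numerical rank of the resolvent

Call $z=E+\mathrm i\tau$ *admissible* if $\tau>0$ and either $|E|\le1$ or $\tau\ge1/4$. All nodes of Lemma 2.2 in the upper half-plane are admissible.

**Theorem 3.1.** Fix $\alpha>0$. Let $z$ be admissible, $U\subseteq V$ and $\chi:U\to[0,1]$. Put $X=\{\chi=0\}$, $Y=\{\chi=1\}$ and $N=2+|\{0<\chi<1\}|$. For $0<\delta,\rho<1/2$, with probability at least $1-\rho$,

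$$\operatorname{rank}_\delta\,[(A_U-z)^{-1}]_{Y,X}\le CN^\alpha\,\mathcal D(\chi)\,\log^C\frac{N(1+1/\tau)}{\delta\rho}.$$

We first bound a commutator in mean square, and then turn that bound into decay of singular values. In Sections 3.1 and 3.2, $H=B+\operatorname{diag}(v)$, where $B$ satisfies the assumptions on $A_0$, and $\chi$ is any real function. For $0<\eta\le1$ put

$$G=(H-\mathrm i\eta)^{-1},\qquad \Phi_\eta=\eta^2\|[\chi,G]\|_F^2,\qquad J=[B,\chi].$$

The matrix $J$ is real and antisymmetric, and $[\chi,G]=GJG$. Therefore

$$\Phi_\eta\le\|J\|_F^2/\eta^2\le C\mathcal D(\chi)/\eta^2.\tag{3.1}$$

We will show that averaging removes almost all of the factor $\eta^{-2}$.

### 3.1. Dependence on one diagonal entry

Fix a vertex $x$. Let $G^0$ be the resolvent of $H$ with row and column $x$ deleted, padded with zeros. Let $b$ be column $x$ of $B$ with its diagonal entry set to zero. Define

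$$\varphi=e_x-G^0b,\qquad w_x=\mathrm i\eta-B_{xx}+b^TG^0b,\qquad \mu_x=\eta\|(\chi-\chi_x)\varphi\|^2.$$

None of these depends on $v_x$. Block inversion gives

$$G=G^0+g_x\varphi\varphi^T,\qquad g_x=\frac1{v_x-w_x},\qquad\operatorname{Im}w_x=\eta\|\varphi\|^2.$$

Since $[\chi,G]e_x=g_x(\chi-\chi_x)\varphi$, we have

$$\Phi_\eta=\eta\sum_x|g_x|^2\mu_x.\tag{3.2}$$

**Lemma 3.2.** There are $\Phi^0_x\in\mathbb R$ and $c_x\in\mathbb C$, independent of $v_x$, such that $|c_x|\le4\mu_x$ and

$$\Phi_\eta=\Phi_x^0+\operatorname{Im}(c_xg_x),\qquad\partial_\eta\Phi_\eta\ge\sum_x\operatorname{Im}(\mathrm ic_xg_x^2).$$

*Proof.* We drop the subscript on $g,w,\mu,c$. Put $R=\operatorname{Im}G=\eta G^*G$ and $R^0=\operatorname{Im}G^0$. On real symmetric matrices, define the symmetric bilinear form $Q(X,Y)=\operatorname{tr}(J^TXJY)$. Then $\Phi_\eta=Q(R,R)$.

Let $\psi=J\varphi$ and $j=\varphi^*J\varphi$. Antisymmetry shows that $\varphi^T\psi=0$ and that $j$ is purely imaginary. Applying $[\chi,G]=GJG$ to $e_x$ gives $(\chi-\chi_x)\varphi=G\psi=G^0\psi$. Thus

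$$|\psi^TR^0\psi|\le\psi^*R^0\psi=\mu.$$

We also have $\psi=(H-\mathrm i\eta)(\chi-\chi_x)\varphi$, and $(H-\mathrm i\eta)\varphi$ is a multiple of $e_x$. It follows that $j=-2\mathrm i\eta\,\varphi^*(\chi-\chi_x)\varphi$. By Cauchy–Schwarz, $|j|^2\le4\mu\operatorname{Im}w$.

For $s\in\mathbb C$ let $P(s)=\operatorname{Im}(s\varphi\varphi^T)$. Expanding and using $\varphi^TJ\varphi=0$, we find

$$Q(R^0,P(s))=\operatorname{Im}(s\,\psi^TR^0\psi),\qquad Q(P(s),P(s'))=-\tfrac12|j|^2\operatorname{Re}(s\overline{s'}).$$

Now $R=R^0+P(g)$ and $|g|^2=\operatorname{Im}g/\operatorname{Im}w$. The first assertion follows with

$$c=2\psi^TR^0\psi-\frac{|j|^2}{2\operatorname{Im}w}.$$

Finally, $\partial_\eta G=\mathrm iG^2$ is the sum over $x$ of the matrices $\mathrm ig^2\varphi\varphi^T$. The contribution of $x$ to $\partial_\eta\Phi_\eta$ is

$$2Q(R,P(\mathrm ig^2))=2\operatorname{Im}(\mathrm ig^2\psi^TR^0\psi)+|j|^2|g|^2\operatorname{Im}g=\operatorname{Im}(\mathrm icg^2)+\frac{|j|^2|g|^2}{2\operatorname{Im}w}.$$

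The last term is nonnegative. ∎

### 3.2. A bound for commutators

**Proposition 3.3.** For every fixed $\alpha>0$ and all $0<\eta\le1$,

$$\mathbb E\,\Phi_\eta\le C\eta^{-\alpha}\mathcal D(\chi).$$

In the Cauchy case one may take $\alpha=0$.

The idea is to vary the damping $\eta$ and the distribution together, so that their effects nearly cancel. For an integrable function $q$ write $\hat q(w)=\int q(v)(v-w)^{-1}dv$.

Let $p_\theta$ be a smooth family of probability densities with $p_0=p$, and put $q_\theta=\partial_\theta p_\theta$. Let $\mathbb E_\theta$ denote expectation when all $v_x$ have density $p_\theta$. We have $\int q_\theta=0$ and $\int p_\theta\,g_x^2\,dv_x=\hat p_\theta'(w_x)$. Lemma 3.2 therefore gives

$$|\partial_\theta\mathbb E_\theta\Phi_\eta|\le4\sum_x\mathbb E_\theta\big[\mu_x|\hat q_\theta(w_x)|\big],\tag{3.3}$$

$$\frac{d}{d\eta}\mathbb E_\eta\Phi_\eta\ge-4\sum_x\mathbb E_\eta\big[\mu_x|\mathrm i\hat p_\eta'(w_x)+\hat q_\eta(w_x)|\big].\tag{3.4}$$

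For $\eta$ bounded away from zero, $\Phi_\eta$ and its derivative are bounded in $v$, which justifies the differentiations.

*Proof of Proposition 3.3 in the Cauchy case.* By (3.1) we may assume $\eta\le\eta_0=\min(1,\sigma/2)$. Let $p_\theta$ be the Cauchy density of scale $\sigma-\theta$. Then $\hat p_\theta(w)=-1/(w+\mathrm i(\sigma-\theta))$ and $\hat q_\theta=-\mathrm i\hat p_\theta'=-\mathrm i\hat p_\theta^{\,2}$. The right-hand side of (3.4) vanishes, so

$$\mathbb E_\eta\Phi_\eta\le\mathbb E_{\eta_0}\Phi_{\eta_0}\le C\mathcal D(\chi).$$

Next, $|\hat q_\theta(w_x)|\le\int p_\theta|g_x|^2dv_x$ by Jensen's inequality. Equations (3.2) and (3.3) give $|\partial_\theta\mathbb E_\theta\Phi_\eta|\le4\eta^{-1}\mathbb E_\theta\Phi_\eta$. Integration over $0\le\theta\le\eta$ yields $\mathbb E_0\Phi_\eta\le e^4\mathbb E_\eta\Phi_\eta$. ∎

For Gaussian $p$, the choice $\hat q=-\mathrm i\hat p'$ would create negative tails. We correct this using a large parameter $\kappa$. Put

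$$F(w)=-\mathrm i\hat p'(w)+\frac{2\mathrm i}{(w+\mathrm i\kappa)^2},\qquad q(v)=\frac1\pi\operatorname{Im}F(v),\qquad p_\theta=p+\theta q.$$

The function $F$ is analytic on the closed upper half-plane. It equals $\mathrm iw^{-2}+O(|w|^{-3})$ at infinity, and $|F|+|F'|\le C_\kappa|w+\mathrm i|^{-2}$. Cauchy's theorem gives $\hat q=F$ and $\int q=0$. Also $q(v)\sim1/(\pi v^2)$ as $|v|\to\infty$.

Consequently there is $\theta_\kappa\in(0,1]$ such that, for $0\le\theta\le\theta_\kappa$,

$$\frac14\Big(p(v)+\frac\theta{1+v^2}\Big)\le p_\theta(v)\le2\Big(p(v)+\frac\theta{1+v^2}\Big).\tag{3.5}$$

In particular, $p_\theta$ is a probability density. The term left over in (3.4) is

$$\mathrm i\hat p_\eta'(w)+\hat q(w)=\frac{2\mathrm i}{(w+\mathrm i\kappa)^2}+\mathrm i\eta F'(w).\tag{3.6}$$

The next lemma shows that it is small on average. The difficulty is that large values of $w_x$ may be correlated with large values of $\mu_x$.

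**Lemma 3.4.** For all sufficiently large $\kappa$, all $0\le\theta\le\theta_\kappa$ and $0<\eta\le1$,

$$\sum_x\mathbb E_\theta\frac{\mu_x}{|w_x+\mathrm i|^2}\le\frac C\eta\,\mathbb E_\theta\Phi_\eta,\qquad\sum_x\mathbb E_\theta\frac{\mu_x}{|w_x+\mathrm i\kappa|^2}\le C\kappa^{-1/4}\Big(\frac{\mathbb E_\theta\Phi_\eta}\eta+\mathcal D(\chi)\Big),$$

where $C$ does not depend on $\kappa$.

*Proof.* We write $\mathbb E$ for $\mathbb E_\theta$. Fix $x$, and let $\mathcal N$ be its set of neighbors. Define the vectors $u_y=\sqrt\eta\,(\chi-\chi_x)Ge_y$. A superscript $\sharp$ means that $v_x$ is replaced by $-\mathrm i$. Thus $\|u_x^\sharp\|^2=\mu_x/|w_x+\mathrm i|^2$.

*Step 1: comparison with real values of $v_x$.* The vector $(v_x-w_x)u_y$ is affine in $v_x$. Extrapolate it to $-\mathrm i$ from the points $t$ and $t-1$, where $0\le t\le1$. Since $|w_x+\mathrm i|\ge1$, we obtain

$$\|u_y^\sharp\|\le5\big(\|u_y|_{v_x=t}\|+\|u_y|_{v_x=t-1}\|\big).$$

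By (3.5), $p_\theta\ge c$ on $[-1,1]$. Hence $\mathbb E\|u_y^\sharp\|^2\le C\,\mathbb E\|u_y\|^2$. Taking $y=x$ and using (3.2) proves the first inequality.

For general $y$,

$$\|u_y\|^2\le2|g_y|^2\mu_y+2(\chi_x-\chi_y)^2\operatorname{Im}G_{yy},$$

and $\mathbb E\operatorname{Im}G_{yy}\le C$. So the quantities $\mathcal W_x=\sum_{y\in\mathcal N\cup\{x\}}\mathbb E\|u_y^\sharp\|^2$ satisfy

$$\sum_x\mathcal W_x\le C\big(\mathbb E\Phi_\eta/\eta+\mathcal D(\chi)\big).\tag{3.7}$$

*Step 2: moving the neighbors.* Put $\lambda=\kappa^{1/2}$, $\delta=\kappa^{-1/4}$ and $\mathcal E=\{|w_x|>\lambda\}$. For $y\in\mathcal N$ set $v_y'=v_y-\operatorname{sign}(v_y)t_y$, with independent $t_y$ uniform on $[0,\delta]$. Leave the other coordinates unchanged. The resolvent identity gives

$$u_x^\sharp(v)=u_x^\sharp(v')+\sum_{y\in\mathcal N}(v_y'-v_y)\,G^\sharp_{yx}(v')\,u_y^\sharp(v).\tag{3.8}$$

The damping at $x$ is at least one, so $|G^\sharp_{yx}|^2\le\operatorname{Im}G^\sharp_{yy}$. Given $v$, the expectation of $\operatorname{Im}G^\sharp_{yy}(v')$ is at most $\pi/\delta$. The sum in (3.8) thus has mean square norm at most $C\delta\mathcal W_x$.

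*Step 3: the first term of (3.8) on $\mathcal E$.* Let $k=|\mathcal N|$. We have $|v_y'|\le\max(|v_y|,1)$, so (3.5) gives $p_\theta(v_y)\le Cp_\theta(v'_y)$. The joint density of $(v_{\mathcal N},v'_{\mathcal N})$ is therefore at most

$$C\delta^{-k}\prod_{y\in\mathcal N}p_\theta(v_y')\,\mathbf 1\{|v_y-v_y'|\le\delta\}.$$

Subtract a common number $t$ from all $v_y$ with $y\in\mathcal N$. The term $b^TG^0b$ in $w_x$ becomes $b_{\mathcal N}^T(K-t)^{-1}b_{\mathcal N}$, where $K=(G^0_{\mathcal N})^{-1}$ has negative definite imaginary part. As a function of $t$, this is the Stieltjes transform of a positive measure of mass $\|b\|^2$.

By (2.3), $\mathcal E$ meets each such line in a set of length at most $C/\lambda$. It therefore meets each cube of side $2\delta$ in a set of volume at most $C\delta^{k-1}/\lambda$. Integrating first over $v_{\mathcal N}$ gives

$$\mathbb E\big[\mathbf 1_{\mathcal E}(v)\|u_x^\sharp(v')\|^2\big]\le C\mathcal W_x/(\delta\lambda).$$

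Together with Step 2, this yields $\mathbb E[\mathbf 1_{\mathcal E}\|u_x^\sharp\|^2]\le C\kappa^{-1/4}\mathcal W_x$.

The ratio $|w_x+\mathrm i|^2/|w_x+\mathrm i\kappa|^2$ is at most $1$ everywhere, and at most $4/\kappa$ outside $\mathcal E$. Summing over $x$ and applying (3.7) completes the proof. ∎

*Proof of Proposition 3.3 in the Gaussian case.* Let $y(\eta)=\mathbb E_\eta\Phi_\eta$. By (3.4), (3.6) and Lemma 3.4,

$$y'\ge-C\kappa^{-1/4}\big(y/\eta+\mathcal D(\chi)\big)-C_\kappa y.$$

Choose $\kappa$ large and then $\eta_0\le\theta_\kappa$ small, so that $y'\ge-(\alpha/\eta)(y+\mathcal D(\chi))$ for $\eta\le\eta_0$. Then $\eta^\alpha(y+\mathcal D(\chi))$ is nondecreasing. Applying (3.1) at $\eta_0$ gives $y(\eta)\le C\eta^{-\alpha}\mathcal D(\chi)$.

By (3.3) and the first inequality of Lemma 3.4, $|\partial_\theta\mathbb E_\theta\Phi_\eta|\le C_\kappa\eta^{-1}\mathbb E_\theta\Phi_\eta$. Hence $\mathbb E_0\Phi_\eta\le e^{C_\kappa}y(\eta)$. For $\eta>\eta_0$, use (3.1). ∎

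### 3.3. From commutators to ranks

Fix a vertex set $\Omega$ and a function $d:\Omega\to\mathbb R$. Let $P_s$ and $\bar P_s$ be the coordinate projectors onto $\{d\le s\}$ and $\{d\ge s\}$. A matrix $T$ has *type* $(h,r,\delta)$ if

$$\operatorname{rank}_\delta(\bar P_{s+h}TP_s)\le r\qquad\text{for all }s\in h\mathbb Z.$$

The ramps $\chi^{h,s}=\operatorname{clip}((d-s)/h)$ satisfy

$$\sum_{s\in h\mathbb Z}\mathcal D(\chi^{h,s})\le\mathcal D(d)/h^2.\tag{3.9}$$

**Lemma 3.5.** Suppose that $T$ has type $(h,r,\delta)$, that $\|T^{-1}\|\le K$, and that $\|[T,\chi^{h,s}]\|_F^2\le\gamma$ for all $s\in h\mathbb Z$. For every integer $m\ge1$, the matrix $T^{-1}$ has type

$$\big(2mh,\ m(r+4K^2\gamma),\ 2^{-m}K+2K^2\delta\big).$$

*Proof.* Fix $s\in h\mathbb Z$. Put $\chi_0=I$ and $\chi_l=\chi^{h,s+(2l-1)h}$ for $1\le l\le m$, and let $X_l=\chi_lT^{-1}P_s$. For $l\ge1$ we have $\chi_lP_s=0$ and $\chi_l(I-\chi_{l-1})=0$. Therefore

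$$X_l=T^{-1}[T,\chi_l]T^{-1}P_s=T^{-1}[T,\chi_l]X_{l-1}-T^{-1}\chi_lT(I-\chi_{l-1})T^{-1}P_s.$$

The matrix $T^{-1}[T,\chi_l]$ has at most $4K^2\gamma$ singular values greater than $1/2$. By the type assumption, the last term is within $K^2\delta$ of a matrix of rank at most $r$.

By induction, $X_l$ is a matrix of rank at most $l(r+4K^2\gamma)$ plus an error of norm $\epsilon_l$, where $\epsilon_0\le K$ and $\epsilon_l\le\epsilon_{l-1}/2+K^2\delta$. Finally, $\bar P_{s+2mh}T^{-1}P_s=\bar P_{s+2mh}X_m$. ∎

**Lemma 3.6.** Fix $\alpha>0$. Let $|\Omega|\le N$ with $N\ge2$, let $z$ be admissible, and let $0<\delta<1/2$. With probability at least $1/2$,

$$\operatorname{rank}_\delta\big(\bar P_1(A_\Omega-z)^{-1}P_0\big)\le CN^\alpha\mathcal D(d)\log^C(N/\delta).$$

*Proof.* Put $H=A_\Omega-E$. Every diagonal shift of $H$ has type $(h,\mathcal D(d)/h^2,0)$, because at most $\mathcal D(d)/h^2$ edges change $d$ by $h$ or more. If $\tau\ge1/4$, one application of Lemma 3.5 to $H-\mathrm i\tau$ proves the claim, with $h=1/(2m)$ and $m$ of order $\log(1/\delta)$.

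Assume now that $\tau<1/4$, so that $|E|\le1$. By (2.2), there is $\eta_*=c/N\le1/2$ such that, with probability at least $3/4$, $H$ has no eigenvalue in $[-\eta_*,\eta_*]$. Fix an integer $k\ge4/\alpha$ and put

$$\eta=\max(2\tau,\eta_*),\qquad\eta_l=\eta^{l/k}\quad(0\le l\le k),\qquad\eta_{k+1}=\tau.$$

Let $G_l=(H-\mathrm i\eta_l)^{-1}$ and $T_0=H-\mathrm i$. For $1\le l\le k+1$, let $T_l=(H-\mathrm i\eta_l)G_{l-1}$. Then

$$T_l=I+\mathrm i(\eta_{l-1}-\eta_l)G_{l-1},\qquad T_l^{-1}=I-\mathrm i(\eta_{l-1}-\eta_l)G_l.\tag{3.10}$$

The differences $\eta_{l-1}-\eta_l$ lie in $[c/N,1]$. On the event above, $\|T_l^{-1}\|\le K=\max(3,\eta_*^{-1/k})$ for all $l$.

Set $h_l=(2m)^{l-k-2}$. For $l\ge1$, (3.10) gives $\|[T_l,\chi]\|_F^2\le\Phi_{\eta_{l-1}}$ for every $\chi$. By Proposition 3.3 with exponent $\alpha/2$, (3.9) and Markov's inequality, with probability at least $3/4$,

$$\sum_{l=0}^{k+1}\sum_{s\in h_l\mathbb Z}\|[T_l,\chi^{h_l,s}]\|_F^2\le\gamma:=CN^{\alpha/2}\mathcal D(d)/h_0^2.$$

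On the intersection of the two events, apply Lemma 3.5 successively to $T_0,\dots,T_{k+1}$, with gaps $h_0,\dots,h_{k+1}$. By (3.10), a type for $T_l^{-1}$ gives the same type for $G_l$ and $T_{l+1}$, with the error multiplied by at most $CN$.

Since $h_{k+2}=1$, the matrix $G_{k+1}$ has type

$$\big(1,\ Cm^{3(k+2)}N^\alpha\mathcal D(d),\ 2^{-m}N^C\big).$$

Take $m$ of order $\log(N/\delta)$. ∎

*Proof of Theorem 3.1.* Let $M=A_U-z$ and $t=\lceil\log_2(1/\rho)\rceil$. For $0\le l<t$, split $U$ into

$$\mathcal I=\{\chi\le l/t\},\qquad\Omega=\{l/t<\chi<(l+1)/t\},\qquad\mathcal O=\{\chi\ge(l+1)/t\}.$$

Eliminating $\Omega$ leaves a Schur complement $S$ with

$$S_{\mathcal O,\mathcal I}=M_{\mathcal O,\mathcal I}-M_{\mathcal O,\Omega}M_\Omega^{-1}M_{\Omega,\mathcal I}.\tag{3.11}$$

At most $9t^2\mathcal D(\chi)$ edges change $\chi$ by $1/(3t)$ or more. Deleting them from the three off-diagonal blocks alters (3.11) by a matrix of rank at most $27t^2\mathcal D(\chi)$. What remains is $\bar P_1M_\Omega^{-1}P_0$, for $d=3t\chi-3l-1$, multiplied on both sides by matrices of bounded norm.

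Here $\mathcal D(d)\le9t^2\mathcal D(\chi)$. The $t$ sets $\Omega$ are disjoint, so the events of Lemma 3.6 are independent. At least one of them occurs with probability at least $1-\rho$.

For that $l$, identity (2.1) transfers the rank bound to $[M^{-1}]_{\mathcal O,\mathcal I}$, with the error multiplied by at most $\tau^{-2}$. This block contains $[M^{-1}]_{Y,X}$. Using Lemma 3.6 with tolerance $c\delta\min(1,\tau^2)$ proves the theorem. ∎

## 4. Computing the trace

We call $\mathcal G$ a *lattice graph* of dimension $D\ge2$ if its vertices are placed at sites of $\{1,\dots,\ell\}^D$ so that the following hold, for a fixed $b$:

- $\ell^D\le bn$, and each site holds at most $b$ vertices;
- adjacent vertices have sites at maximum-norm distance at most one.

The placement is part of the input. After grouping sites, this includes every stencil of bounded range with a bounded number of unknowns per site.

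**Theorem 4.1.** Fix $\alpha>0$ and $c_0\ge1$. Let $A$ be as in (1.1), let $f$ be sectorial, and let $0<\varepsilon<1/2$. There is a randomized algorithm that, with probability at least $1-n^{-c_0}$, computes to absolute accuracy $\varepsilon$ both $\operatorname{tr}f(A)$ and all entries $[f(A)]_{xy}$ with $x=y$ or $x$ adjacent to $y$. It also computes $f(A)u$, for a given vector $u$, with error at most $\varepsilon\|u\|$. The number of operations is at most

1. $n\log^C(n/\varepsilon)$ for lattice graphs with $D=2$ or $D=3$;
2. $n^{\omega(D-2)/D+\alpha}\log^C(n/\varepsilon)$ for lattice graphs with $D\ge4$;
3. $n^{1+\alpha}\log^C(n/\varepsilon)$ if $\mathcal G$ excludes a fixed minor, in particular if it is planar.

The probability is over the diagonal and the algorithm. The constant $C$ does not depend on $A_0$.

With $f=\operatorname{sign}$, rounding the trace gives the exact inertia of $A$.

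We first reduce the theorem to resolvents. By (2.2) and the tails of $p$, the eigenvalues of $A$ have moduli in $[n^{-C},n^C]$ with the required probability. Apply Lemma 2.2 with tolerance $\varepsilon/(2n)$, and treat nodes in the lower half-plane by conjugation.

It remains to approximate $M^{-1}$, where $M=A-z$, for polylogarithmically many admissible $z$. We may assume that $\|M\|$, $1/\tau$ and the reciprocal of the required accuracy are at most $\Lambda=(n/\varepsilon)^C$.

We apply Theorem 3.1 with $\rho=\Lambda^{-C}$. We combine Lemma 2.3 with Markov's inequality, losing a factor $\Lambda^C$ in the error. A union bound then covers all uses of these two results.

### 4.1. Lattice graphs

We use a form of the hierarchical interpolative factorization [HY16], with orthogonal transformations as in [CCB20].

At level $j$, put $L=2^j$. The *walls* are the hyperplanes on which some coordinate is divisible by $L$. They bound open cubes, called *cells*. The open facets of the cells are the *faces*, and sites lying on two or more walls form the *wires*. At level $0$ every site is on a wire. At the top level $j_*=O(\log n)$, all sites lie in one cell.

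Let $S^{(j)}(M)$ be the Schur complement obtained by eliminating all vertices in the cells of level $j$. For a face $F$, let $F'$ consist of all other vertices on the walls.

**Lemma 4.2.** Fix $\alpha>0$ and let $0<\delta<1/2$. With probability at least $1-1/\Lambda$, all levels $j$ and all faces $F$ satisfy

$$\operatorname{rank}_\delta S^{(j)}(M)_{F',F}\le r_j:=\big\lceil C2^{j(D-2+\alpha)}\log^C(\Lambda/\delta)\big\rceil.$$

*Proof.* The block is $M_{F',F}$ minus the terms $M_{F',Q}M_Q^{-1}M_{Q,F}$ for the two cells $Q$ adjacent to $F$. The matrix $M_{F',F}$ has rank $O(L^{D-2})$, since only vertices next to the boundary of $F$ contribute.

In the term for $Q$, only $[M_Q^{-1}]_{Y,X}$ matters. Here $X$ is the layer of $Q$ next to $F$, and $Y$ is the union of the layers next to its other facets. The set $X\cap Y$ has $O(L^{D-2})$ vertices.

For $s=1,2,4,\dots$, consider the vertices of $X$ whose distance from the other facets lies in $[2s,4s)$. Divide them into $O((L/s)^{D-2})$ sets $X'$ of diameter at most $s$. On $Q$, the function $\chi=\operatorname{clip}(\operatorname{dist}(\cdot,X')/s)$ vanishes on $X'$ and equals one on $Y$. It has energy $O(s^{D-2})$ and differs from one at $O(s^D)$ vertices.

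Theorem 3.1, with exponent $\alpha/D$ and tolerance $\delta\Lambda^{-C}$, bounds the numerical rank of $[M_Q^{-1}]_{Y,X'}$ by $Cs^{D-2+\alpha}\log^C(\Lambda/\delta)$. The claim follows from

$$\sum_{s\le L}(L/s)^{D-2}s^{D-2+\alpha}\le CL^{D-2+\alpha}.\qquad∎$$

The algorithm starts from $M$, with all variables active. For $j=1,\dots,j_*$ it performs three steps.

- **(a)** Eliminate the active variables in each cell.
- **(b)** For each face $F$, let $X_F$ be the block coupling its active variables to all other active variables. If $F$ has more than $4r_j+1$ active variables, apply Lemma 2.3 to $X_F$. Complete the resulting basis to a real orthogonal matrix and change variables on $F$. Call the variables outside that basis *redundant*. All blocks $X_F$ are taken before these changes of variables.
- **(c)** Set to zero all couplings between redundant variables and variables outside their own face. Then eliminate the redundant variables.

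*Proof of Theorem 4.1, parts 1 and 2.*

*Accuracy.* Changing entries of a Schur complement is equivalent to making the same change in the matrix before elimination. At any time, the computation is therefore an exact block elimination of $W^T\tilde MW$. Here $W$ is the product of the orthogonal transformations, and the symmetric matrix $\tilde M-M$ collects the changes made in (c).

We claim that, at step (b) of level $j$, the block $X_F$ is a submatrix of $S^{(j)}(\tilde M)_{F,F'}$ after orthogonal transformations on both sides.

Each face of a lower level lies in a single cell or a single face of level $j$. Thus $W$ respects these cells and faces. The eliminated variables are all those in the cells, together with some redundant variables on the faces. When such a redundant variable was eliminated, it was coupled only to its own face. Its elimination changed only the diagonal block of one face of level $j$. These diagonal blocks enter neither the pivots nor the couplings used to eliminate variables inside cells. Omitting those eliminations therefore leaves $X_F$ unchanged, which proves the claim.

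Let $\delta_j$ be $\delta$ plus the value of $\|\tilde M-M\|$ after level $j$. While $\delta_{j-1}\le\tau/2$, Section 2.2 and Lemma 4.2 show that $X_F$ is within $\Lambda^C\delta_{j-1}$ of a matrix of rank at most $r_j$. Lemma 2.3 then gives $\delta_j\le\Lambda^C\delta_{j-1}$.

Choose $\delta=\Lambda^{-C'j_*}$ with $C'$ large. Then all pivots are invertible and $\tilde M^{-1}$ has the required accuracy. Moreover, $\log(1/\delta)=O(\log^2(n/\varepsilon))$.

*Cost.* Two active variables are coupled only if they lie in a common closed cell. At the start of level $j$, each closed cell contains $O(r_j)$ active variables. Indeed, it contains a bounded number of compressed faces and $O(L^{D-2})$ wire vertices of level $j-1$. There are $O(n2^{-jD})$ cells, so the total cost is

$$O\Big(\sum_jn2^{-jD}r_j^\omega\Big)\le n\log^C(n/\varepsilon)\sum_{j\le j_*}2^{j(\omega(D-2+\alpha)-D)}.$$

For $D\le3$, the exponent is negative when $\alpha$ is small, because $\omega<3$. For $D\ge4$ the top level dominates. After renaming $\alpha$, these are the stated bounds.

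*Output.* The factorization applies $\tilde M^{-1}$ to a vector within the same cost. For the entries, we run through the eliminations backwards [ET75]. Suppose that a set $\mathcal I$ was eliminated from the current matrix $T$ and was coupled only to $\mathcal K$. Put $Z=T_{\mathcal I}^{-1}T_{\mathcal I,\mathcal K}$. For $y\notin\mathcal I$,

$$[T^{-1}]_{\mathcal I,y}=-Z[T^{-1}]_{\mathcal K,y},\qquad[T^{-1}]_{\mathcal I}=T_{\mathcal I}^{-1}+Z[T^{-1}]_{\mathcal K}Z^T.$$

Use these identities and undo the orthogonal transformations. Level by level, this gives the inverse on all pairs of active variables in a common closed cell, at cost $O(r_j^\omega)$ per cell. At level $0$, these pairs include the diagonal and all edges. ∎

### 4.2. Graphs excluding a minor

Here no coordinates are available, so we first construct functions of small energy. We use two published results.

- A graph on $N$ vertices with bounded degree and a fixed excluded minor has $k$th smallest Laplacian eigenvalue $\lambda_k=O(k/N)$ [KLPT11].
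- A graph of bounded degree carries $k$ disjointly supported nonzero functions $u$ with $\mathcal D(u)\le O(k^6)\lambda_k\|u\|^2$ [LOT14].

**Lemma 4.3.** Let $\mathcal G$ exclude a fixed minor, and let $U\subseteq V$ have $N\ge C$ vertices. In $N\log^C\Lambda$ operations one can find, with probability at least $1-1/\Lambda$, a function $\chi:U\to[0,1]$ with

$$\mathcal D(\chi)\le C,\qquad|\{\chi=0\}|\ge N/2,\qquad|\{\chi=1\}|\ge cN/\log^2N.$$

*Proof.* *Step 1: an auxiliary function, which need not be computed.* Take $k=2^{12}$. Every induced subgraph on $N'\ge k$ vertices carries a nonzero $u\ge0$ with $|\operatorname{supp}u|\le N'/k$ and $\mathcal D(u)\le C\|u\|^2/N'$.

For $l\in\mathbb Z$ put $a_l=|\{u>2^l\}|$ and $\psi_l=\operatorname{clip}(2^{-l}u-1)$. Then

$$\sum_l4^l\mathcal D(\psi_l)\le\mathcal D(u),\qquad\|u\|^2\le16\sum_l4^la_{l+1}.$$

Indices with $a_l>16a_{l+1}$ contribute at most a quarter of the last sum. Hence some $l$ satisfies $0<a_l\le16a_{l+1}$ and $\mathcal D(\psi_l)\le Ca_{l+1}/N'$.

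Starting from $U$, choose such a function, remove the vertices on which it equals one, and repeat. Stop once at least $N/k$ vertices have been removed; at most $2N/k$ have then been removed. Let $\psi$ be the maximum of the chosen functions, each extended by zero.

If $\psi_x>\psi_y$, then $y$ is never removed. So $\psi_x-\psi_y$ is at most the corresponding difference in the round attaining $\psi_x$. Consequently

$$\mathcal D(\psi)\le C,\qquad|\{\psi=1\}|\ge N/k,\qquad|\operatorname{supp}\psi|\le N/128.$$

*Step 2: rows of a resolvent.* Let $\mathcal L$ be the Laplacian of the subgraph on $U$. Put $\nu=K/N$ for a large constant $K$, and let $\Pi=\nu(\mathcal L+\nu)^{-1}$. This matrix is doubly stochastic, and $\|\psi-\Pi\psi\|^2\le\mathcal D(\psi)/\nu$.

Thus at least $N/(2k)$ rows of $\Pi$ have mass at least $1/2$ on $\operatorname{supp}\psi$. Each such row has mass at least $1/4$ on entries of size at least $32/N$. By pigeonholing, there is $q=16s/N\le1$, with $s$ a power of two, such that at least $cN/\log N$ rows each contain at least $c/(q\log N)$ entries of size at least $q$.

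*Step 3: the algorithm.* Draw $s$ independent uniform vertices, let $\xi$ be their counting vector, and set

$$h=\Pi\xi,\qquad\chi=\operatorname{clip}(4h/q-1).$$

Each row from Step 2 has $h_x\ge q$ with probability at least $c/\log N$. So, with probability at least $c/\log^2N$, this holds at $cN/\log^2N$ or more vertices.

Since $\|h\|_1=s$, at most $N/4$ vertices have $\chi>0$. Also,

$$\mathcal D(\min(h,q))\le\langle\mathcal Lh,\min(h,q)\rangle\le\nu sq,$$

which gives $\mathcal D(\chi)\le K$.

Try all values of $s$, repeat polylogarithmically many times, and test the three required properties. It suffices to compute $h$ to inverse polynomial accuracy, which takes nearly linear time [ST14]. ∎

*Proof of Theorem 4.1, part 3.*

*The recursion tree.* Put $t=\lceil\log^4n\rceil$. Given a set $U$ of size $N$ above the constant in Lemma 4.3, compute $\chi$. Choose $0\le l<t$ so that the set $\Omega$ in (3.11) has at most $N/t$ vertices. The children of $U$ are

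$$U_1=\mathcal I\cup\Omega,\qquad U_2=\Omega\cup\mathcal O,\qquad\Omega.$$

Each has size at most $(1-c/\log^2n)N$, and their sizes sum to at most $(1+2/t)N$. The tree therefore has depth $O(\log^3n)$, and each level has total size $O(n)$. The tree is independent of $v$.

*An exact identity.* Let $S$ be the Schur complement of $\Omega$ in $M_U$. Let $K_U$ have the blocks $S_{\mathcal O,\mathcal I}$ and $S_{\mathcal I,\mathcal O}$, and zeros elsewhere. Eliminating $\Omega$ from $M_U-K_U$ leaves a block diagonal matrix. Hence, with inverses padded by zeros,

$$Z^0:=(M_U-K_U)^{-1}=M_{U_1}^{-1}+M_{U_2}^{-1}-M_\Omega^{-1},\qquad M_U^{-1}=(I+Z^0K_U)^{-1}Z^0.\tag{4.1}$$

All matrices in (4.1), including $(I+Z^0K_U)^{-1}=M_U^{-1}(M_U-K_U)$, have norm at most $\Lambda^C$.

Apply Theorem 3.1 to $\operatorname{clip}(t\chi-l)$, which has energy $O(t^2)$, and solve (2.1) for $S_{21}$. This gives

$$\operatorname{rank}_\delta K_U\le r:=\lceil Cn^{\alpha/2}\log^C(\Lambda/\delta)\rceil.$$

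*The computation.* Invert directly at the leaves. At an inner node, substitute the approximate inverses of the children into (3.11) and (4.1). This gives operators $\tilde K$ and $\tilde Z$ approximating $K_U$ and $Z^0$. Apply Lemma 2.3 to $\tilde K$ to obtain $W$, and define the approximate inverse at $U$ to be

$$\tilde Z-\tilde ZW\,(I+W^T\tilde K\tilde ZW)^{-1}\,W^T\tilde K\tilde Z.\tag{4.2}$$

By the Woodbury identity, this equals $(I+\tilde ZWW^T\tilde K)^{-1}\tilde Z$. Its error is at most $\Lambda^C$ times the sum of $\delta$ and the errors of the children, provided that this sum is sufficiently small. It therefore suffices to take $\log(1/\delta)$ of order $\log^3n\cdot\log\Lambda$.

Store the correction in (4.2) as two explicit factors of width $O(r)$. Applying the approximate inverse at $U$, or its transpose, then costs $Nr\log^Cn$. Building the correction takes $O(r)$ such applications for the children and $O(Nr^2)$ further operations. Each diagonal or edge entry is obtained from those of the children in $O(r)$ operations.

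Summing over the tree gives $nr^2\log^Cn\le n^{1+\alpha}\log^C(n/\varepsilon)$. ∎

## 5. Other approaches

*Probing.* Stochastic probing applies to general sparse matrices and remains under active development [PFJ26, RSV26]. On a lattice, a distance-$d$ coloring needs on the order of $d^D$ vectors. When $f$ is singular on the spectrum, polynomial approximation gives at best algebraic convergence in $d$. Theorem 4.1 uses low rank in place of decay, and its cost is polylogarithmic in $1/\varepsilon$.

*Hierarchical solvers.* Rigorous low-rank bounds and fast factorizations are known for coercive elliptic problems [BH03, SSO21]. The iterated cutoffs in Lemma 3.5 follow the pattern of [BH03]. The factorization in Section 4.1 is essentially that of [HY16, CCB20], and its use for selected inversion appears in [HIF23]. For indefinite problems, the complexity of these methods depends on a rank bound that can fail: for the homogeneous Helmholtz equation, see [EZ18]. Theorem 3.1 supplies such a bound for (1.1).

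*Determinants.* For graph Laplacians on arbitrary graphs, the log-determinant can be approximated to constant additive error in about $m+n^{3/2}$ operations, where $m$ is the number of edges [LY26]. That method relies on the sign structure of Laplacians. The overlapping splitting (4.1) is related to the factorization of fermion determinants in [CGS17]. The ratios (3.10) are those of Hasenbusch's mass preconditioning [Has01].

*Disordered media.* It is a classical prediction that the number of open transmission channels is comparable to the conductance [Dor84, Bee97]. The use of disorder to justify linear-scaling algorithms was investigated in [Sac03]. Proposition 3.3 is an upper bound on a Kubo conductivity. Its proof draws on Lloyd's observation that Cauchy noise acts like damping [Llo69] and on Büttiker's picture of dephasing probes [But86]. Diffusion itself is studied for particular models in [Fu26, QD26]. Our argument needs only an upper bound, but needs it uniformly in the graph and in $A_0$.

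## 6. Conclusions & Outlook

For a sparse symmetric matrix with a Gaussian or Cauchy random diagonal, effective conductance bounds the numerical rank of the resolvent. As a result, traces and diagonals of singular matrix functions can be computed to high accuracy in nearly linear time on lattices of dimension two and three. The same holds in almost linear time on minor-free graphs of bounded degree.

The theorem concerns the matrix $A$ itself and gives no high-accuracy algorithm for the unperturbed matrix $A_0$. It is an asymptotic statement in exact arithmetic, and we have not tested the algorithms numerically. In the Gaussian case, the constants in our proof grow very quickly as $\sigma\to0$.

Two extensions remain open here. Lemma 3.2 uses real symmetry, so the complex Hermitian matrices of lattice gauge theory are not covered. The construction of $p_\theta$ uses the positivity of $p$ on the whole line, so compactly supported distributions are not covered either.
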